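\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\Le}{\mathcal P}
\newcommand{\tP}{\widetilde P}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[White noise dispersion for 3D Euler]
{3D incompressible Euler equations with white noise dispersion: unconditional well-posedness in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
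We add to the Euler equations on the three dimensional torus a second order dispersive term whose ten coefficients are white noises in time. This term is linear, comes from a local stress which does no work, and may be arbitrarily small. We prove that every $L^2$ datum then has exactly one adapted weak solution of finite energy, with no regularity or admissibility condition. This solution is global, conserves energy and keeps the smoothness of its datum. It is the strong limit of the viscous solutions and, for smooth data, the limit in law of solutions with a rapidly varying random dispersion.
\end{abstract}

\maketitle

\section{Introduction}

The velocity of an ideal incompressible fluid in a periodic box obeys the Euler equations
$$
\partial_t u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad x\in\T^3,\ t>0 .
$$
A smooth datum gives a unique smooth solution for a short time \cite{MB}, but there is no satisfactory global theory. On the one hand, singularities form. This was shown in \cite{El} for $C^{1,\alpha}$ data on $\R^3$, and recent preprints obtain it for smooth data on $\R^3$ \cite{OAI} and on $\T^3$ \cite{ABC}. On the other hand, convex integration \cite{DS} produces infinitely many global weak solutions from every $L^2$ datum \cite{Wi}, and these need not conserve energy. Even with viscosity, weak solutions of finite energy are not unique \cite{BV}.

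Whether a noise can repair these defects is a central question in stochastic fluid dynamics, see \cite{Fl}. A linear It\^o noise, which acts as a damping, prevents blow-up with high probability \cite{GV}, and a suitable superlinear noise prevents it almost surely \cite{Ba}. Neither respects the energy balance. For the Navier--Stokes equations, a strong and well chosen transport noise gives global smooth solutions with high probability \cite{FL}, \cite{Ag}. For the Euler equations, related noises delay blow-up with high probability \cite{JR}. As for weak solutions, their non-uniqueness survives the addition of a stochastic force \cite{HZZ} or of a transport noise \cite{HLP}.

For the nonlinear Schr\"odinger equation, a conservative noise which removes singularities is known. Following \cite{dBD}, Debussche and Tsutsumi \cite{DT} multiplied the dispersion by a white noise and proved that the quintic equation on the line becomes globally well posed in $L^2$. Pathwise versions and extensions are found in \cite{CG}, \cite{DR}, \cite{Ro1}. A rough modulation also improves the Cauchy theory of strongly non-resonant equations such as the periodic Korteweg--de Vries equation \cite{CGLLO}, \cite{GLLO}, \cite{Ro2}. In \cite{DR}, regularization by noise for the Euler and Navier--Stokes equations is recalled as an open problem.

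Here we bring white noise dispersion to the Euler equations. A natural source of dispersion in a fluid is the antisymmetric part of the viscosity tensor, called odd viscosity \cite{Av}. It dissipates no energy and generates waves whose frequency is quadratic in the wave number \cite{dW}. In an incompressible three dimensional fluid with symmetric stress it has ten components, and we take them to be white noises in time.

There are three difficulties. First, there is no dissipation and no escape to infinity, and ten Brownian motions leave the Fourier modes strongly correlated. Second, all we know about a weak solution is that $u\otimes u$ is integrable, so that a Strichartz estimate must accept the divergence of an $L^1$ function as a source. Third, the nonlinearity loses a derivative, and in the equation for a difference of solutions this loss is not removed by the usual commutator.

We start from the method of \cite[Proposition 3.2]{DT}, which estimates the Fourier transform of the squared modulus of a linear wave. We combine it with a recursion over time scales, which uses the adaptedness of the source, on intervals whose length depends on the frequency as in \cite{KT}. The outcome is that \emph{every} weak solution lies in $L^2_tB^{-9/20}_{6,\infty}$, whereas the energy only gives $B^{-1}_{6,\infty}$. Any exponent above $-1/2$ is enough to close energy estimates with cubic and quartic correctors. These correctors are a multilinear form of the It\^o--Tanaka trick \cite{FGP}. They play the role of the normal forms used for unconditional uniqueness in \cite{BIT}, \cite{GLLO}.

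We conclude that an arbitrarily weak, linear, conservative noise suppresses both blow-up and non-uniqueness for the three dimensional Euler equations, with probability one and for all data of finite energy.

\section{Preliminaries and main results}

Let $\T^3=(\R/2\pi\Z)^3$ carry its normalized measure. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$, and $(\cdot,\cdot)$ for the scalar product. Let $H$ be the space of real, divergence free, mean zero $L^2$ vector fields, and $\Le$ the orthogonal projection onto $H$. The subspace $H^s\subset H$ has the norm $\|f\|_{H^s}^2=\sum_k|k|^{2s}|\hat f(k)|^2$. We use the conventions $(f\otimes g)_{ij}=f_ig_j$, $(\nabla f)_{ij}=\partial_if_j$, $(\dv R)_j=\sum_i\partial_iR_{ij}$, and set
$$
\NN(f,g)=-\Le\dv(f\otimes g),\qquad e(f)=\nabla f+(\nabla f)^T .
$$

The strain $e(f)$ takes its values in the space of traceless symmetric matrices, which is Euclidean for $X:Y=\mathrm{tr}(XY)$ and has dimension five. The skew-symmetric endomorphisms of this space are the odd viscosity tensors. We fix an arbitrary basis $\eta_1,\dots,\eta_{10}$ of them. In particular, nothing is assumed about the size of the $\eta_j$.

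Let $\beta=(\beta_1,\dots,\beta_{10})$ be a Brownian motion on a stochastic basis $(\Omega,\F,\PP,(\F_t))$ satisfying the usual conditions. We fix a deterministic force $F\in C^\infty(\R_+\times\T^3)$ with values in $H$, and consider
\begin{equation}\label{eq}
\left\{
\begin{array}{l}
\displaystyle du+(u\cdot\nabla u-\nu\Delta u-F)\,dt+d\nabla p=\sum_{j=1}^{10}\dv\big(\eta_je(u)\big)\circ d\beta_j,\\
\dv u=0,\qquad u(0)=u_0 .
\end{array}
\right.
\end{equation}
Our subject is the case $\nu=0$. We allow $\nu\ge0$ in order to treat the inviscid limit. The random stress does no work, since $\eta_je(u):e(u)=0$ at every point. With $A_jf=\Le\dv(\eta_je(f))$, the It\^o form of \eqref{eq} is
\begin{equation}\label{ito}
du=\Big(\nu\Delta u+\frac12\sum_jA_j^2u+\NN(u,u)+F\Big)dt+\sum_jA_ju\,d\beta_j .
\end{equation}
The fourth order term yields no Sobolev smoothing: for $\nu=0$ the linear flow is an isometry of every $H^s$.

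A \emph{weak solution} is an adapted process with weakly continuous paths in $H$ which satisfies \eqref{ito} for each Fourier mode. We require no energy inequality, no moment bound and no further regularity.

\begin{Theorem}\label{main}
Let $\nu\ge0$ and $u_0\in H$. Equation \eqref{eq} has a weak solution $u$ on $\R_+$, and any two weak solutions with datum $u_0$ are indistinguishable. Almost surely, $u\in C(\R_+;H)$ and
\begin{equation}\label{energy}
\|u(t)\|^2+2\nu\int_0^t\|\nabla u\|^2dr=\|u_0\|^2+2\int_0^t(F,u)\,dr,\qquad t\ge0,
\end{equation}
the viscous term being absent if $\nu=0$. If $v$ is the solution with datum $v_0$, then for all $T,s>0$
\begin{align}
\E\sup_{t\le T}\|u(t)-v(t)\|&\le C\|u_0-v_0\|,\label{lip}\\
\E\sup_{t\le T}\|u(t)\|_{H^s}&\le C_s\big(1+\|u_0\|_{H^s}\big).\label{sob}
\end{align}
The constants do not depend on $\nu$, and depend on $u_0,v_0$ only through a bound for their $L^2$ norms. If $u_0$ is smooth, then almost surely $u\in C(\R_+;H^s)$ for all $s$.
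\end{Theorem}

It follows that there is no anomalous dissipation in finite time, however rough the datum.

\begin{Theorem}\label{inviscid}
Let $u_0\in H$ and let $u^\nu$ be the solution with viscosity $\nu$. For every $T>0$,
$$
\lim_{\nu\to0}\E\Big(\sup_{t\le T}\|u^\nu(t)-u^0(t)\|+\nu\int_0^T\|\nabla u^\nu\|^2dt\Big)=0 .
$$
\end{Theorem}

The last result is the counterpart of \cite[Theorem 2.2]{DT}. Let $\zeta$ be a continuous process in $\R^{10}$ such that $b_\vep(t)=\vep\int_0^{t/\vep^2}\zeta(r)\,dr$ converges in law to $\beta$ in $C([0,T];\R^{10})$ as $\vep\to0$, for each $T$. Consider
\begin{equation}\label{eqeps}
\partial_tu=\nu\Delta u+\NN(u,u)+F+\frac1\vep\sum_j\zeta_j\Big(\frac t{\vep^2}\Big)A_ju,\qquad u(0)=u_0 .
\end{equation}

\begin{Theorem}\label{diffusion}
Let $\nu\ge0$ and let $u_0\in H$ be smooth. Let $u_\vep$ be the maximal smooth solution of \eqref{eqeps} and $T_\vep$ its lifetime. For all $T,s>0$, we have $\PP(T_\vep\le T)\to0$ as $\vep\to0$, and $u_\vep\mathbf 1_{\{T_\vep>T\}}$ converges in law in $C([0,T];H^s)$ to the solution of \eqref{eq}.
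\end{Theorem}

\begin{Remark}
A constant odd viscosity has the Navier--Stokes scaling $\ell u(\ell^2t,\ell x)$, for which $L^2$ is supercritical. The same holds for a white noise multiplying a first order operator with constant coefficients. For $\nu=0$, $F=0$, the scaling of \eqref{eq} is $\ell^3u(\ell^4t,\ell x)$, and $L^2$ is subcritical. Two is thus the lowest differential order at which scaling favours a result like Theorem \ref{main}.
\end{Remark}

\begin{Remark}
Some non-degeneracy of the noise is necessary. By Proposition \ref{symbol} below, a six dimensional space of tensors acts trivially on fields independent of $x_3$. If only these tensors are used, the non-unique planar Euler flows of \cite{Wi} remain solutions. Note also that our null sets depend on the datum, and that we make no claim about non-adapted solutions or about the limit of vanishing noise.
\end{Remark}

Below, $L,M,N$ denote numbers in $\{1,2,4,\dots\}$. The $P_N$ are smooth radial Littlewood--Paley multipliers, supported in $N/2\le|k|\le2N$, with $\sum_NP_N=I$ on mean zero functions. We put $\tP_N=P_{N/2}+P_N+P_{2N}$, with $P_{1/2}=0$, and
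$$
\delta=\frac1{20},\qquad [f]=\sup_NN^{-1/2+\delta}\|P_Nf\|_6 .
$$
Constants implied by $\lesssim$ may depend on the $\eta_j$, but never on $\nu$. Bernstein's inequality gives, for $1\le p\le q\le\infty$,
\begin{equation}\label{bern}
\begin{gathered}
\|\tP_Nf\|_6\lesssim N^{1/2-\delta}[f],\qquad
\|\tP_Nf\|_\infty\lesssim\min\big(N^{1-\delta}[f],\,N^{3/2}\|f\|\big),\\
\|\tP_N\Le\dv R\|_q\lesssim N^{1+3/p-3/q}\|R\|_p .
\end{gathered}
\end{equation}

\section{The linear equation and Strichartz type estimates}

We first compute the dispersion relation.

\begin{Proposition}\label{symbol}
There is a basis $q_1,\dots,q_{10}$ of the real cubic forms on $\R^3$ such that, for $f\in H$ and $k\ne0$,
$$
\widehat{A_jf}(k)=\theta_j(k)\,\frac k{|k|}\times\hat f(k),\qquad\theta_j(k)=\frac{q_j(k)}{|k|}.
$$
\end{Proposition}

\begin{proof}
The tensors $\eta Z=(X:Z)Y-(Y:Z)X$, with $X,Y$ symmetric and traceless, span all odd viscosity tensors. For $f=ae^{ik\cdot x}$ with $a\cdot k=0$,
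$$
\dv(\eta e(f))=-2\big((Xk\cdot a)Yk-(Yk\cdot a)Xk\big)e^{ik\cdot x}=-2(Xk\times Yk)\times f .
$$
Projecting onto $k^\perp$ gives the stated formula with $q(k)=-2\det(Xk,Yk,k)$. Hence $\eta\mapsto q$ is a linear map between spaces of dimension ten, and its range is invariant under $SO(3)$.

The cubic forms are the direct sum of two inequivalent irreducible representations: the harmonic forms and the multiples of $|k|^2$. For $Xk=(k_3,0,k_1)$ and $Yk=(0,k_3,k_2)$, the determinant is $k_3(k_3^2-k_1^2-k_2^2)$, which lies in neither. So the map is onto.
\end{proof}

The function $\theta=(\theta_1,\dots,\theta_{10})$ is odd, homogeneous of degree two, and smooth away from $0$. For $\sigma=\pm1$, let $\Pi_\sigma(k)$ be the orthogonal projection in $\mathbb C^3$ onto the eigenspace of $a\mapsto i|k|^{-1}k\times a$ with eigenvalue $\sigma$. These are the usual helical projections. They are smooth and homogeneous of degree zero, and their sum is the symbol of $\Le$. For $b\in\R^{10}$ and $0\le s\le t$, define
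$$
\widehat{U(b)f}(k)=\sum_{\sigma=\pm1}e^{-i\sigma\theta(k)\cdot b}\,\Pi_\sigma(k)\hat f(k),\qquad
S(t,s)=e^{\nu(t-s)\Delta}U\big(\beta(t)-\beta(s)\big).
$$
Then $U(b)=\exp(\sum b_jA_j)$ is an isometry of each Sobolev space, and $S$ is the propagator of the linear part of \eqref{ito}.

\begin{Lemma}\label{geom}
There is $c>0$ with the following properties.

(i) If $p$, $p+k$, $p+l$, $p+k+l$ lie in a ball $B(p_0,c|p_0|)$, then
$$
|\theta(p+k+l)-\theta(p+k)-\theta(p+l)+\theta(p)|\ge c|k||l| .
$$

(ii) If $k_1,k_2,k_3\in\R^3\setminus\{0\}$ have sum zero and $\sigma_j=\pm1$, then
$$
\Big|\sum_{j=1}^3\sigma_j\theta(k_j)\Big|\ge c\,\min_j|k_j|\,\max_j|k_j| .
$$
\end{Lemma}

\begin{proof}
Near $e_3=(0,0,1)$ we have $p_3/|p|=1-\frac12(p_1^2+p_2^2)+O(|p-e_3|^3)$. The Hessian at $e_3$ of $p_ip_jp_3/|p|$ is therefore that of $p_ip_j$ if $(i,j)\ne(3,3)$, and that of $p_3^2-\frac12(p_1^2+p_2^2)$ otherwise. These Hessians span the symmetric matrices. The span of the $\theta_j$ is rotation invariant, so the matrices $D^2\theta_j(p)$ span the symmetric matrices at every $p\neq0$. By compactness and homogeneity,
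\begin{equation}\label{hess}
|D^2\theta(p)(k,l)|\gtrsim|k||l| .
\end{equation}
The second difference in (i) is an average of $D^2\theta(\cdot)(k,l)$ over points of the ball. As $D^2\theta$ is continuous and homogeneous of degree zero, (i) follows for small $c$.

For (ii), assume $|k_1|\le|k_2|\le|k_3|=1$. Up to sign, the sum equals $D\theta(k_3)k_1+O(|k_1|^2)$ if $\sigma_2=\sigma_3$, and $2\theta(k_3)+O(|k_1|)$ otherwise. Euler's identities $D\theta(p)k=D^2\theta(p)(p,k)$ and $2\theta(p)=D^2\theta(p)(p,p)$, together with \eqref{hess}, settle the case of small $|k_1|$.

By compactness, it remains to see that the sum never vanishes. If it did, we would have $\sum_j\sigma_jq(k_j)/|k_j|=0$ for every cubic form $q$. When the $k_j$ are not collinear, no two are parallel, and some product of three linear forms vanishes at $k_2$ and $k_3$ but not at $k_1$. When they are collinear, we get $|k_3|^2=\pm|k_1|^2\pm|k_2|^2$, whereas $|k_3|=|k_1|+|k_2|$. Both cases are contradictory.
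\end{proof}

The next lemma adapts the computation of \cite[Proposition 3.2]{DT} to a fixed time.

\begin{Lemma}\label{free}
Let $h_N=N^{-7/4}$ and $0<h\le h_N$. If $f\in H$ is deterministic with spectrum in $N/2\le|k|\le2N$, then for $p=6$ and $p=\infty$,
$$
\E\|S(t+h,t)f\|_p^2\lesssim D_p(h)^2\|f\|^2,
$$
where $D_6(h)=h^{-1/4}$ and $D_\infty(h)=N^{3/4}(h_N/h)^{3/8}$.
\end{Lemma}

\begin{proof}
We separate the two helicities and the three components, and split the annulus into a bounded number of pieces. This leaves us with
$$
g(x)=\sum_{l\in\Z^3}c_l\,e^{il\cdot x\pm i\theta(l)\cdot\beta(h)},\qquad\sum_l|c_l|^2\le1,
$$
where the $c_l$ are deterministic and supported in a ball as in Lemma \ref{geom}(i). Let $n=|g|^2$. Then $|\hat n(k)|\le1$, and $\hat n(k)=0$ for $|k|>4N$. For $k\neq0$, Lemma \ref{geom}(i) and Young's inequality give
\begin{align*}
\E|\hat n(k)|^2&\le\sum_{l,l'}|c_{l+k}c_l|\,|c_{l'+k}c_{l'}|\,e^{-c^2h|k|^2|l-l'|^2/2}\\
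&\lesssim\big(1+h^{-3/2}|k|^{-3}\big)\sum_l|c_{l+k}c_l|^2 .
\end{align*}
Let $n_M$ be the part of $n$ with $M\le|k|<2M$. Summing over $k$, we obtain
$$
\E\|n_M\|\lesssim1+\min\big(M^{3/2},\,h^{-3/4}M^{-3/2}\big).
$$
Since $\|n_M\|_q\lesssim M^{3/2-3/q}\|n_M\|$ for $q\ge2$,
\begin{align*}
\E\|g\|_\infty^2=\E\|n\|_\infty&\lesssim N^{3/2}+h^{-3/4}\log(8N),\\
\E\|g\|_6^2=\E\|n\|_3&\lesssim N^{1/2}+\sum_M\min\big(M^2,\,h^{-3/4}M^{-1}\big)\lesssim N^{1/2}+h^{-1/2}.
\end{align*}
Finally, $h_N^{-3/4}\log(8N)\lesssim N^{3/2}$ and $N^{1/2}\le h^{-1/2}$.
\end{proof}

We now add a source. Let $\rho$ be a stopping time bounded by $T$. Let $f$ be an adapted, weakly continuous process in $H$ on $[0,\rho]$, and $R$ a progressively measurable matrix field in $L^1$. We say that \emph{$f$ has stress $R$ on $[0,\rho]$} if $\|f\|$ and $\|R\|_1$ are bounded there by a deterministic constant and if, mode by mode,
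$$
f(t)=S(t,0)f(0)+\int_0^tS(t,r)\Le\dv R(r)\,dr,\qquad t\le\rho .
$$
By variation of constants, a weak solution $u$ which is bounded in $H$ on $[0,\rho]$, and the difference $w=u-v$ of two such solutions, have the stresses
\begin{equation}\label{stress}
R_u=-u\otimes u+\nabla\Delta^{-1}F,\qquad R_w=-u\otimes w-w\otimes v .
\end{equation}

\begin{Proposition}\label{strich}
Let $f$ have stress $R$ on $[0,\rho]$, with $\rho\le T$. Let $\vp$ be an adapted, nonincreasing, right continuous process with values in $[0,1]$. Then
$$
\E\int_0^\rho\vp\,[f]^2dt\le C\sqrt T\,\E\big(\vp(0)\|f(0)\|^2\big)+C\,\E\int_0^\rho\vp\,\big(\|f\|^2+\|R\|_1^2\big)dt,
$$
where $C$ depends only on the $\eta_j$.
\end{Proposition}

\begin{proof}
Set $\vp=0$ on $[\rho,\infty)$ and $R=0$ outside $[0,\rho)$. Fix $N$. For real $s\le t$, let
$$
y(s,t)=\int_s^tS(t,r)P_N\Le\dv R(r)\,dr .
$$
This vanishes for $t\le0$ and is $\F_t$-measurable for $t\ge0$. Put
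$$
a_p(h)^2=\E\int_0^\infty\vp(t)\|y(t-h,t)\|_p^2\,dt,\qquad \alpha^2=\E\int_0^\infty\vp\,\|R\|_1^2\,dt .
$$
By \eqref{bern} and the monotonicity of $\vp$, we have $a_2(h)\lesssim N^{5/2}h\alpha$. Therefore
$$
Z=\sup_{0<h\le h_N}(h_N/h)^{5/8}a_2(h)<\infty .
$$
We shall bound $a_\infty$ by $a_2$, then $a_2$ by $a_\infty$, and deduce $Z\lesssim\alpha$.

For $h\le h_N$ and $r_j=2^{-j}h$, write
$$
y(t-h,t)=\sum_{j\ge1}S(t,t-r_j)\,y(t-2r_j,t-r_j),
$$
where terms with $t\le r_j$ are zero. In the $j$-th term, bound $\vp(t)$ by $\vp(t-r_j)$ and apply Lemma \ref{free} conditionally on $\F_{t-r_j}$. This gives $a_p(h)\lesssim\sum_jD_p(r_j)a_2(r_j)$ for $p=6,\infty$. Hence
\begin{equation}\label{up}
a_\infty(h)\lesssim N^{3/4}(h/h_N)^{1/4}Z,\qquad a_6(h_N)\lesssim h_N^{-1/4}Z .
\end{equation}

Next, $U$ is an isometry and the viscous term has the favourable sign, so
\begin{align*}
\|y(s,t)\|^2&\le2\int_s^t\big|\big(y(s,r),P_N\Le\dv R(r)\big)\big|\,dr\\
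&\lesssim N\int_s^t\|y(s,r)\|_\infty\|R(r)\|_1\,dr .
\end{align*}
Take $s=t-h$, multiply by $\vp(t)\le\vp(r)$, and integrate. With $h'=r-s$, the Cauchy--Schwarz inequality and \eqref{up} yield
$$
a_2(h)^2\lesssim N\alpha\int_0^ha_\infty(h')\,dh'\lesssim(h/h_N)^{5/4}\alpha Z .
$$
Thus $Z\lesssim\alpha$, and $a_6(h_N)^2\lesssim N^{7/8}\alpha^2$.

For $t\le\rho$ we have $P_Nf(t)=y(t-h_N,t)+S(t,s)P_Nf(s)$ with $s=\max(t-h_N,0)$. We apply Lemma \ref{free} to the last term, conditionally on $\F_s$, and find
$$
\E\int_0^\rho\vp\|P_Nf\|_6^2\,dt\lesssim N^{7/8}\Big(\alpha^2+\E\int_0^\rho\vp\|f\|^2dt\Big)+\E\big(\vp(0)\|f(0)\|^2\big)\int_0^T\frac{dt}{\sqrt t}.
$$
It remains to multiply by $N^{-1+2\delta}=N^{-9/10}$ and to sum over $N$.
\end{proof}

\begin{Corollary}\label{expo}
Let $u$ be a weak solution on $[0,\rho]$, with $\rho\le T$ and $\|u\|\le E$. For every $K>0$,
$$
\E\exp\Big(K\int_0^\rho[u]^2dt\Big)\le C(K,T,E,F).
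$$
\end{Corollary}

\begin{proof}
Let $g=\mathbf 1_{[0,\rho)}[u]^2$. Apply Proposition \ref{strich} from time $s$, with $\vp$ the indicator of an event of $\F_s$ contained in $\{\rho>s\}$. We get $\E(\int_s^{s+h}g\,dt\,|\,\F_s)\le C\sqrt h$ for $h\le1$.

We conclude by Khasminskii's argument. Choose $h$ with $CK\sqrt h\le\frac12$. Ordering the times and conditioning successively gives $\E((K\int_s^{s+h}g\,dt)^n\,|\,\F_s)\le n!\,2^{-n}$. The conditional exponential moment on $[s,s+h]$ is thus at most $2$, and we iterate over $\lceil T/h\rceil$ intervals.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Multilinear forms and their correctors}

Let $n\in\{3,4\}$ and let $N_1,\dots,N_n$ be dyadic. Consider the region
$$
\big\{(k_1,\dots,k_n)\in(\R^3)^n:\ k_1+\dots+k_n=0,\ \ N_j/2\le|k_j|\le2N_j\big\}.
$$
A smooth function $m$ on this region has \emph{size $\mu$} if, after elimination of one variable $k_i$ with $N_i\sim\max_jN_j$,
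$$
\Big|\prod_{j\ne i}(N_j\partial_{k_j})^{\alpha_j}m\Big|\le C_\alpha\mu\qquad\text{for all multi-indices }\alpha_j .
$$
By the chain rule, the choice of $i$ does not matter, and a function satisfying such bounds in all $n$ variables has size $\mu$ after restriction. In particular, a smooth homogeneous function of $k_j$ of degree $d$ has size $N_j^d$. Sizes multiply.

A \emph{block} of size $\mu$ with frequencies $N_1,\dots,N_n$ is a form on $H^n$,
$$
Q(f_1,\dots,f_n)=\sum_{k_1+\dots+k_n=0}m(k)\big(\hat f_1(k_1),\dots,\hat f_n(k_n)\big),
$$
whose symbol $m$, with values in the $n$-linear forms on $\mathbb C^3$, is smooth, supported in the above region and of size $\mu$. The Fourier transform of $m$ on $\R^{3(n-1)}$ has $L^1$ norm $O(\mu)$. So $Q$ is a superposition of integrals of products of translates of the $\tP_{N_j}f_j$, and
\begin{equation}\label{holder}
|Q(f_1,\dots,f_n)|\lesssim\mu\prod_j\|\tP_{N_j}f_j\|_{p_j},\qquad\sum_j\frac1{p_j}=1,\quad1\le p_j\le\infty .
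\end{equation}

We call a block \emph{non-resonant} if $n=3$, or if $n=4$ and $N_4\le\epsilon_0\min(N_1,N_2,N_3)$. The small constant $\epsilon_0$ is fixed in the next proof. In a nonzero non-resonant block, the two largest frequencies are comparable.

\begin{Lemma}\label{corr}
Let $Q$ be a non-resonant block of size $\mu$, and let $L$ and $N$ be the smallest and the largest of $N_1,N_2,N_3$. There is a block $Q^\sharp$ with the same frequencies and of size $\mu(LN)^{-2}$, uniformly in $\nu\ge0$, with the following property. If each $f_j$ has stress $R_j$ on $[0,\rho]$, then on this interval
\begin{equation}\label{corrid}
dQ^\sharp(f_1,\dots,f_n)=\big(-Q(f_1,\dots,f_n)+Q^\flat\big)dt+d\mathcal M,
\end{equation}
where $\mathcal M$ is a stochastic integral with bounded integrand and
$$
Q^\flat=\sum_jQ^\sharp(f_1,\dots,f_{j-1},\Le\dv R_j,f_{j+1},\dots,f_n).
$$
\end{Lemma}

\begin{proof}
For $\sigma\in\{\pm1\}^n$, set $\omega_\sigma=\sum_j\sigma_j\theta(k_j)$ and $d_\sigma=\frac12|\omega_\sigma|^2+\nu\sum_j|k_j|^2$. We define $Q^\sharp$ by the symbol
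$$
m^\sharp(k)=\sum_\sigma\frac1{d_\sigma}\,m(k)\big(\Pi_{\sigma_1}(k_1)\,\cdot\,,\dots,\Pi_{\sigma_n}(k_n)\,\cdot\,\big).
$$
The process $e^{i\sigma_j\theta(k_j)\cdot\beta}\Pi_{\sigma_j}(k_j)\hat f_j(k_j)$ is absolutely continuous, and $e^{-i\omega_\sigma\cdot\beta}$ has the drift $-\frac12|\omega_\sigma|^2e^{-i\omega_\sigma\cdot\beta}$. All sums are finite, so \eqref{corrid} follows from the product rule.

It remains to check that $1/d_\sigma$ has size $(LN)^{-2}$. Order the indices so that $N_1\le N_2\le N_3$. For $n=3$, Lemma \ref{geom}(ii) gives $|\omega_\sigma|\gtrsim LN$. For $n=4$, we apply that lemma to $(k_1,k_2,k_3+k_4)$. The corresponding sum differs from $\omega_\sigma$ by $O(N_4N)=O(\epsilon_0LN)$, so the same lower bound holds if $\epsilon_0$ is small.

Suppose that $L/N$ is small and $\sigma_2=\sigma_3$. With $l=k_1$ if $n=3$ and $l=k_1+k_4$ if $n=4$, we have
$$
\theta(k_2)+\theta(k_3)=-\int_0^1D\theta(k_2+rl)\,l\,dr,
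$$
so that $\omega_\sigma$ has size $LN$. In the other cases $|\omega_\sigma|\gtrsim N^2$, because either $L\sim N$ or $\omega_\sigma=\pm2\theta(k_3)+O(LN)$, and $\omega_\sigma$ has size $N^2$. In every case the scaled derivatives of $d_\sigma$ are $O(d_\sigma)$. Those of $1/d_\sigma$ are then $O(1/d_\sigma)=O((LN)^{-2})$.
\end{proof}

We use \eqref{corrid} in an integrated form. Let $G\ge1$ be a progressively measurable process with integrable paths on $[0,\rho]$. Let $K>0$, and let $\tau\le\rho$ be a stopping time. Set $\vp(t)=\exp(-K\int_0^tG\,dr)$ and, for a bounded process $Z$,
$$
\B(Z)=\E\Big(Z(0)-\vp(\tau)Z(\tau)-K\int_0^\tau\vp\,GZ\,dt\Big).
$$
This is finite because $K\int_0^\tau\vp G\,dt\le1$. Omitting the arguments $f_j$, we deduce from \eqref{corrid} that
\begin{equation}\label{parts}
\E\int_0^\tau\vp\,Q\,dt=\B(Q^\sharp)+\E\int_0^\tau\vp\,Q^\flat\,dt .
\end{equation}

The blocks come from energy identities. Let $\Lambda$ be a Fourier multiplier whose symbol $\lambda\ge0$ is radial, has bounded support, and satisfies
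\begin{equation}\label{weight}
|\partial^\alpha\lambda(k)|\le C_\alpha\bar\lambda(|k|)\,|k|^{-|\alpha|},\qquad k\ne0,
\end{equation}
where $\bar\lambda$ is nondecreasing and $\bar\lambda(2r)\lesssim\bar\lambda(r)$. Define
$$
I_\lambda(f,g,h)=2\big(\NN(f,g),\Lambda h\big),\qquad J_\lambda(f,g,h)=\tfrac12\big(I_\lambda(f,g,h)+I_\lambda(f,h,g)\big).
$$
These forms are continuous on $H^3$. We expand them into blocks by inserting $P_{N_1},P_{N_2},P_{N_3}$. The partial sums over $\max N_j\le M$ converge as $M\to\infty$ and are uniformly bounded on bounded sets, so the expansion can be integrated term by term.

\begin{Lemma}\label{comm}
Let $L=\min N_j$ and $N=\max N_j$. The blocks of $I_\lambda$ have size $\min(N_2,N_3)\bar\lambda(N)$. The blocks of $J_\lambda$ have size $L\bar\lambda(N)$.
\end{Lemma}

\begin{proof}
Up to the factor $\hat g(k_2)\cdot\hat h(k_3)$ and the cut-offs, the two summands are
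$$
-2i\big(\hat f(k_1)\cdot k_2\big)\lambda(k_3)\qquad\text{and}\qquad i\big(\hat f(k_1)\cdot k_2\big)\big(\lambda(k_2)-\lambda(k_3)\big).
$$
As $\dv f=0$, we may replace $\hat f(k_1)\cdot k_2$ by $-\hat f(k_1)\cdot k_3$. This gives the first claim, and also the second if $N_1>N/16$. If $N_1\le N/16$, then $\lambda(k_2)-\lambda(k_3)=-\int_0^1\nabla\lambda(k_2+rk_1)\cdot k_1\,dr$ has size $N_1N^{-1}\bar\lambda(N)$, and the second claim follows again.
\end{proof}

\subsection{A priori estimates}

In this subsection, $u$ and $v$ are weak solutions on $[0,\rho]$ with deterministic data, where $\rho\le T$ and $\|u\|,\|v\|\le E$. Constants may depend on $T$, $E$ and $F$. We take
$$
G=1+[u]^2+[v]^2,
$$
whose paths are integrable by Proposition \ref{strich}.

\begin{Proposition}\label{diff}
There are $K$ and $C$ such that $w=u-v$ satisfies, for every stopping time $\tau\le\rho$,
$$
\E\Big(\vp(\tau)\|w(\tau)\|^2+\nu\int_0^\tau\vp\,\|\nabla w\|^2dt\Big)\le C\|w(0)\|^2 .
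$$
\end{Proposition}

\begin{proof}
Let $\psi\in C_0^\infty(\R^3)$ be radial, with $0\le\psi\le1$ and $\psi(0)=1$. The symbol $\lambda(k)=\psi(k/\ell)$ satisfies \eqref{weight} with $\bar\lambda=1$, uniformly in $\ell\ge1$. Since $U$ is an isometry commuting with $\Lambda$, the noise does not appear in the energy identity:
\begin{equation}\label{enw}
\frac d{dt}(\Lambda w,w)+2\nu(\Lambda\nabla w,\nabla w)=J_\lambda(u,w,w)+I_\lambda(w,v,w).
\end{equation}
We apply $\E\int_0^\tau\vp\,(\cdot)\,dt$ and expand the right side into blocks. As before, $L$ and $N$ are the extreme frequencies of a block. There are $O(1)$ nonzero blocks for each pair $(L,N)$.

Let $N_0$ be a large number, chosen below. The blocks with $N\le N_0$ have a sum bounded by $C(N_0)\|w\|^2$. To all the others we apply \eqref{parts}. We shall show that the moduli of all the correctors add up to $O(N_0^{-1}\|w\|^2)$, and those of all the remainders to $O(Y)$, where
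$$
Y=[w]^2+G\|w\|^2 .
$$
We use \eqref{bern} and \eqref{holder} throughout, together with the following consequences of \eqref{stress}:
$$
\|R_u\|_1+\|R_v\|_1\lesssim1,\qquad\|R_w\|_1\lesssim\|w\| .
$$
A block is called \emph{exceptional} if it comes from $I_\lambda$ and $N_1\le\epsilon_0N/256$.

\smallskip\noindent
\emph{Step 1: blocks which are not exceptional.} By Lemma \ref{comm}, such a block $Q$ has size $L$, so $Q^\sharp$ has size $L^{-1}N^{-2}$. With the factor of lowest frequency in $L^\infty$, we get
$$
|Q^\sharp|\lesssim L^{1/2}N^{-2}\|w\|^2 .
$$
In each term of $Q^\flat$, we place the source in $L^1$ and the other two factors in $L^\infty$. This bounds the term by
$$
L^{-1}N^{-2}\big(N\cdot L^{1-\delta}N^{1-\delta}+L\cdot N^{2-2\delta}\big)\,\|R_f\|_1[g][h],
$$
where $(f,g,h)$ is a permutation of $(u,w,w)$ or of $(v,w,w)$. In all cases $\|R_f\|_1[g][h]\lesssim Y$. Hence $|Q^\flat|\lesssim(LN)^{-\delta}Y$. Both bounds sum as required.

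\smallskip\noindent
\emph{Step 2: exceptional blocks.} Now $N_1=L$ and $N_2,N_3\ge N/8$. The block $Q$ has size $N$, and $Q^\sharp$ has size $L^{-2}N^{-1}$. Therefore
$$
|Q^\sharp(w,v,w)|+|Q^\sharp(w,F,w)|\lesssim L^{-1/2}N^{-1}\|w\|^2 .
$$
For the source in the first argument we use the exponents $(3/2,6,6)$:
$$
|Q^\sharp(\Le\dv R_w,v,w)|\lesssim L^{-2}N^{-1}\cdot L^2\|w\|\cdot N^{1-2\delta}[v][w]\lesssim N^{-2\delta}Y .
$$
These bounds also sum as required over $L\le N$, $N>N_0$. What is left of $Q^\flat$ is
\begin{equation}\label{left}
Q^\sharp\big(w,\NN(v,v),w\big)+Q^\sharp\big(w,v,\NN(u,w)\big)+Q^\sharp\big(w,v,\NN(w,v)\big).
\end{equation}

\smallskip\noindent
\emph{Step 3: quartic blocks.} Each term of \eqref{left} is a quartic form in $f_1,f_2,f_3,f_4$. Here $f_1,f_2$ are the arguments of $\NN$, $f_3$ is the other factor of high frequency, and $f_4=w$ is the factor of frequency $L$. Exactly one of $f_1,f_2,f_3$ is $w$.

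Insert $P_{M_1},P_{M_2}$ in front of $f_1,f_2$. The expansion converges boundedly, as before. We obtain blocks $V$ with frequencies $(M_1,M_2,M_3,L)$, where $M_3\in\{N_2,N_3\}$. Apart from the two new cut-offs, the symbol of $V$ depends only on $(k_3,k_4)$. It is the product of the symbol of $Q^\sharp$ and of the symbol of $-\Le\dv$ at $-k_3-k_4$. So $V$ has size $L^{-2}$.

Let $M_-\le M'\le M$ be the numbers $M_1,M_2,M_3$ in increasing order, and note that $M\ge N/8$. Each quadruple $(L,M_-,M',M)$ occurs $O(1)$ times in total.

Suppose first that $M_-<L/\epsilon_0$. Then $L,M_-\le M/32$, so $M'\sim M$ if $V\ne0$. We estimate $V$ directly:
$$
|V|\lesssim L^{-2}L^{1-\delta}M_-^{1-\delta}\,[w][f]\,\|\tP_{M'}g\|\,\|\tP_Mh\|,
$$
where $(f,g,h)$ is a permutation of $(f_1,f_2,f_3)$. We sum over $M'\sim M$ by the Cauchy--Schwarz inequality, and then over $M_-<L/\epsilon_0$. The result is $O(L^{-2\delta}[w][f]\|g\|\|h\|)=O(L^{-2\delta}Y)$, which is summable in $L$.

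Suppose now that $M_-\ge L/\epsilon_0$. Then $V$ is non-resonant, $M'\sim M$, and we apply \eqref{parts} a second time. The corrector $V^\sharp$ has size $(LM_-M)^{-2}$, hence
$$
|V^\sharp|\lesssim L^{-1/2}M_-^{-1/2}M^{-2}\|w\|^2 .
$$
Consider the term of $V^\flat$ with the source at frequency $L$. We place this source and the factor of frequency $M_-$ in $L^\infty$, and get the bound
$$
(LM_-M)^{-2}L^4M_-^{3/2}\|w\|^2\le M^{-1/2}\|w\|^2 .
$$
In the other three terms we use $\|\tP_Lw\|_\infty\lesssim L^{3/2}\|w\|$, and treat $f_1,f_2,f_3$ as in Step 1. With $(f,g,h)$ a permutation of $(f_1,f_2,f_3)$, each is bounded by a constant times
$$
L^{-1/2}(M_-M)^{-\delta}\,\|w\|\,\|R_f\|_1[g][h]\lesssim L^{-1/2}(M_-M)^{-\delta}Y .
$$
The last three bounds sum as required over $L\le M_-\le M$, $M>N_0/8$.

\smallskip\noindent
\emph{Step 4: conclusion.} Let
$$
\Sigma=\E\Big(\vp(\tau)\|w(\tau)\|^2+K\int_0^\tau\vp\,G\|w\|^2dt\Big),
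$$
which is finite. The first term of \eqref{enw} contributes $-\B((\Lambda w,w))$. All the bounds above are uniform in $\ell$ and $K$. Letting $\ell\to\infty$ and using Fatou's lemma, we obtain
\begin{equation}\label{absorb}
\begin{split}
\Sigma+2\nu\E\int_0^\tau\vp\|\nabla w\|^2dt\le{}&\|w(0)\|^2+\frac C{N_0}\big(\|w(0)\|^2+\Sigma\big)\\
&+C(N_0)\,\E\int_0^\tau\vp\,Y\,dt .
\end{split}
\end{equation}
Proposition \ref{strich}, applied to $w$ on $[0,\tau]$ with the weight $\vp$, gives
$$
\E\int_0^\tau\vp\,Y\,dt\lesssim\|w(0)\|^2+\E\int_0^\tau\vp\,G\|w\|^2dt\le\|w(0)\|^2+\frac\Sigma K .
$$
We choose first $N_0$ and then $K$ large, and absorb $\Sigma$ in \eqref{absorb}.
\end{proof}

For Sobolev norms, one corrector is enough. We take $v=u$ in the definition of $G$.

\begin{Proposition}\label{reg}
Let $s>0$, $\kappa\ge1$ and
$$
X=1+\sum_{k\neq0}\big(|k|^{-2}+\kappa^{-2}\big)^{-s}|\hat u(k)|^2 .
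$$
There are $K$ and $C$, independent of $\kappa$, such that $\E(\vp(\tau)X(\tau))\le CX(0)$ for every stopping time $\tau\le\rho$.
\end{Proposition}

\begin{proof}
The process $X$ is bounded. The symbol $\lambda(k)=\psi(k/\ell)(|k|^{-2}+\kappa^{-2})^{-s}$ satisfies \eqref{weight} with $\bar\lambda(r)=\min(r,\kappa)^{2s}$, uniformly in $\ell$ and $\kappa$. We have
$$
\frac d{dt}\big(1+(\Lambda u,u)\big)\le J_\lambda(u,u,u)+2(\Lambda F,u).
$$
The last term and the blocks with $N\le N_0$ are bounded by $C(N_0)$.

Let $Q$ be a block with $N>N_0$. Its corrector has size $\bar\lambda(N)L^{-1}N^{-2}$. Write $u=u'+u''$ with $u'=\sum_{M\le2^{-10}N}P_Mu$, and put
$$
a=N^{1-\delta}[u],\qquad\xi=\big(X/\bar\lambda(N)\big)^{1/2}.
$$
Then $\|u'\|_\infty\lesssim a$ and $\|u''\|\lesssim\xi$. The two factors of high frequency in $Q^\sharp$ are $O(a)$ in $L^\infty$ and $O(\xi)$ in $L^2$. It follows that $|Q^\sharp|\lesssim L^{1/2}N^{-2}X$. The terms of $Q^\flat$ containing $F$ obey the same bound, since $F$ is smooth and $X\ge1$.

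For the other terms, we split $u\otimes u$ into three parts:
$$
\|u'\otimes u'\|_\infty\lesssim a^2,\qquad\|u'\otimes u''+u''\otimes u'\|\lesssim a\xi,\qquad\|u''\otimes u''\|_1\lesssim\xi^2 .
$$
If the source is in the argument of lowest frequency, we place the other two factors in $L^2\times L^2$, $L^2\times L^\infty$ and $L^\infty\times L^\infty$ respectively. Each part contributes
$$
O\big(\bar\lambda(N)N^{-2}a^2\xi^2\big)=O\big(N^{-2\delta}[u]^2X\big).
$$
If the source is in one of the other arguments, $u'\otimes u'$ does not contribute, by the location of its spectrum. We place the factor of frequency $L$ in $L^\infty$, and the remaining factor in $L^2$ or $L^\infty$. Each of the two parts contributes
$$
O\big(\bar\lambda(N)L^{-1}N^{-1}\cdot L^{1-\delta}[u]\cdot a\xi^2\big)=O\big((LN)^{-\delta}[u]^2X\big).
$$

So the correctors add up to $O(N_0^{-1}X)$ and the remainders to $O(GX)$. Let $\Sigma=\E(\vp(\tau)X(\tau)+K\int_0^\tau\vp GX\,dt)$. As in \eqref{absorb}, the limit $\ell\to\infty$ gives
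$$
\Sigma\le X(0)+\frac C{N_0}\big(X(0)+\Sigma\big)+\frac{C(N_0)}K\,\Sigma,
$$
and we conclude in the same way.
\end{proof}

\begin{Corollary}\label{sup}
If moreover $u$ and $v$ have continuous paths in $H$, then
\begin{gather*}
\E\sup_{t\le\rho}\|w\|+\E\Big(\nu\int_0^\rho\|\nabla w\|^2dt\Big)^{1/2}\le C\|w(0)\|,\\
\E\sup_{t\le\rho}\|u\|_{H^s}\le C_s\big(1+\|u_0\|_{H^s}\big).
\end{gather*}
\end{Corollary}

\begin{proof}
Let $Z$ be $\|w\|^2$ or $X$. Stopping $\vp Z$ when it first reaches $[r,\infty)$ gives $\PP(\sup\vp Z\ge r)\le CZ(0)/r$. Hence $\E\sup(\vp Z)^{2/3}\lesssim Z(0)^{2/3}$. By H\"older's inequality and Corollary \ref{expo},
$$
\E\sup Z^{1/2}\le\big(\E\,\vp(\rho)^{-2}\big)^{1/4}\big(\E\sup(\vp Z)^{2/3}\big)^{3/4}\lesssim Z(0)^{1/2}.
$$
For $Z=X$ we let $\kappa\to\infty$ by monotone convergence. The viscous term is bounded by using Proposition \ref{diff} with $\tau=\rho$, the Cauchy--Schwarz inequality and Corollary \ref{expo}.
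\end{proof}

\subsection{Construction of the solution}

We need the classical local theory, with $\beta$ replaced by any $b\in C(\R_+;\R^{10})$ such that $b(0)=0$. The equation is understood as
\begin{equation}\label{path}
u=U(b)y,\qquad\partial_ty=\nu\Delta y+U(-b)\big(\NN(u,u)+F\big),\qquad y(0)=u_0 .
\end{equation}

\begin{Lemma}\label{local}
Let $u_0\in H$ be smooth. Problem \eqref{path} has a unique maximal solution in $\bigcap_sC([0,T^*);H^s)$, and $\|u\|_{H^3}$ is unbounded if $T^*=T^*(b,\nu)$ is finite.

Suppose that $T<T^*(b,\nu)$, that $b_n\to b$ uniformly on $[0,T]$, and that $\nu_n\to\nu$. Then $T<T^*(b_n,\nu_n)$ for large $n$, and the corresponding solutions converge to $u$ in $C([0,T];H^s)$ for all $s$.
\end{Lemma}

\begin{proof}
The operators $U(b)$ are isometries commuting with derivatives. The standard energy inequalities for the Euler equations \cite[Chapter 3]{MB} are therefore unchanged. For integers $s\ge3$, and for two solutions $u,v$, they read
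$$
\frac d{dt}\|u\|_{H^s}\le C_s\|u\|_{H^3}\|u\|_{H^s}+\|F\|_{H^s},\qquad\frac d{dt}\|u-v\|\le C\|v\|_{H^3}\|u-v\| .
$$
The first also holds for Galerkin approximations. On an interval depending only on $\|u_0\|_{H^3}$ and $F$, the approximations of $y$ are thus bounded and uniformly Lipschitz in every $H^s$. Ascoli's theorem gives a solution there, and the blow-up criterion follows. The second inequality gives uniqueness.

Let $T_n$ be the first time at which $\|u_n\|_{H^3}$ reaches $1+\sup_{[0,T]}\|u\|_{H^3}$, with $T_n=T$ if this does not happen on $[0,T]$. The functions $y_n(\cdot\wedge T_n)$ are bounded and uniformly Lipschitz in every $H^s$. Any subsequence has a further subsequence along which $T_n\to T'$ and these functions converge uniformly in every $H^s$. The limit solves \eqref{path} on $[0,T']$, so it equals $y$ there. Then $\|u_n(T_n)\|_{H^3}\to\|u(T')\|_{H^3}$, which forces $T_n=T$ for large $n$. The convergence follows.
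\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $u,v$ be weak solutions with the same datum. For $E>\|u_0\|$, set
$$
\rho=T\wedge\inf\{t:\ \max(\|u(t)\|,\|v(t)\|)>E\}.
$$
By weak continuity, both norms are at most $E$ on $[0,\rho]$. Weakly continuous paths are locally bounded, so almost surely $\rho=T$ for large $E$. Proposition \ref{diff} with $\tau=t\wedge\rho$ gives $u(t\wedge\rho)=v(t\wedge\rho)$, because $\vp>0$. This proves uniqueness.

Next let $u_0$ be smooth, and let $u$ be given by Lemma \ref{local} with $b=\beta$. By that lemma, $\{T^*>t\}$ is an open set of paths on $[0,t]$, on which $u(t)$ depends continuously on the path. So $u$ is adapted. It is a weak solution up to $T^*$ and satisfies \eqref{energy}. In particular, $\|u(t)\|\le E=\|u_0\|+\int_0^T\|F\|\,dr$ for $t\le T$, $t<T^*$.

Apply Corollary \ref{sup} with $\rho=T\wedge\inf\{t:\|u(t)\|_{H^3}\ge r\}$, which is smaller than $T^*$. We get
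$$
\PP(T^*\le T)\le\frac{C(1+\|u_0\|_{H^3})}r,
$$
with $C$ independent of $r$. Hence $T^*=\infty$ almost surely.

Finally, let $u_0\in H$, and let $u^n$ be the solutions whose data are the Fourier truncations of $u_0$. They obey the same bound $E$. By Corollary \ref{sup}, they form a Cauchy sequence in $L^1(\Omega;C([0,T];H))$, and also in $L^1(\Omega;L^2(0,T;H^1))$ if $\nu>0$. The limit is a weak solution with continuous paths which satisfies \eqref{energy}. Corollary \ref{sup} with $\rho=T$ now gives \eqref{lip} and \eqref{sob}.
\end{proof}

\section{Equation \eqref{eq} as a limit of viscous equations and of equations with random dispersion}

\begin{proof}[Proof of Theorem \ref{inviscid}]
Let $v_0\in H$ be smooth with $\|v_0\|\le\|u_0\|$, and let $v^\nu$ be the solution with datum $v_0$ and viscosity $\nu$. Since \eqref{lip} is uniform in $\nu$,
$$
\E\sup_{t\le T}\|u^\nu-u^0\|\le2C\|u_0-v_0\|+\E\sup_{t\le T}\|v^\nu-v^0\| .
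$$
Almost surely $v^0$ is global and smooth, so $v^\nu\to v^0$ in $C([0,T];H)$ by Lemma \ref{local}. By \eqref{energy} and dominated convergence, the last term tends to zero. We then let $v_0\to u_0$. Subtracting the identities \eqref{energy} for $u^\nu$ and $u^0$ shows that the expected dissipation tends to zero as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diffusion}]
Equation \eqref{eqeps} is \eqref{path} with $b=b_\vep$. Let $\mathcal O$ be the set of continuous paths on $[0,T]$, starting from $0$, for which $T^*>T$. It is open by Lemma \ref{local}, and has full Wiener measure by the proof of Theorem \ref{main}. The portmanteau theorem gives $\PP(b_\vep\in\mathcal O)\to1$, which is the first assertion.

Consider the map into $C([0,T];H^s)$ which sends $b\in\mathcal O$ to the solution of \eqref{path}, and every other path to $0$. It is measurable, and continuous at every point of $\mathcal O$. The continuous mapping theorem gives the second assertion.
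\end{proof}

\end{document}
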